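\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Zed}{\mathbb{Z}}
\newcommand{\Orb}{\mathcal{O}}

\begin{document}
\title{Obstructing chirally cosmetic surgery}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The torus knots $T_{2,r}$ and their mirrors are the only nontrivial knots in $S^3$ on which two different slopes of the same sign give homeomorphic manifolds. Heegaard Floer correction terms determine the slopes and the Alexander polynomial, and quasimorphisms built from a pseudo-Anosov flow then rule out hyperbolic knots.
\end{abstract}

\section{Introduction}

Let $S^3_{p/q}(K)$ be the result of $p/q$-surgery on a nontrivial knot $K\subset S^3$. How much does this manifold remember of the slope? Two different slopes are \emph{purely cosmetic} if they give the same oriented manifold, and \emph{chirally cosmetic} if they give the same manifold with opposite orientations.

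Two kinds of chirally cosmetic pairs are known: the slopes $\pm p/q$ on an amphichiral knot, and a family of pairs of the same sign on the torus knots $T_{2,r}$. The chirally cosmetic surgery conjecture says that there are no others (see \cite{iis,ito}). We prove it for slopes of the same sign:

\begin{thm}\label{main}
Suppose that two different slopes of the same sign on a nontrivial knot $K$ give homeomorphic manifolds. Then, after mirroring if necessary, $K=T_{2,r}$ for some odd $r\geq 3$, and the slopes are
\[\frac{r(2q+1)}{q}\quad\text{and}\quad\frac{r(2q+1)}{q+1},\qquad\text{where $q>0$ and $r$ divides $2q+1$.}\]
\end{thm}

All of these pairs are chirally cosmetic \cite{mathieu,rong}. We do not treat slopes of opposite signs. For $L$-space knots that case is already known, so we obtain the whole conjecture for them:

\begin{thm}\label{lspace}
Let $K$ be a nontrivial knot with a positive $L$-space surgery. Unless $K=T_{2,r}$, different slopes on $K$ give non-homeomorphic manifolds.
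\end{thm}

\paragraph{Background.} Gordon and Luecke showed that no finite slope on a nontrivial knot gives $S^3$ \cite{gl}. Mathieu found the chirally cosmetic pairs on the trefoil \cite{mathieu}, and the classification for torus knots follows from work of Rong \cite{rong} (see the appendix of \cite{iis}).

Ozsv\'ath and Szab\'o proved that a cosmetic pair of the same sign must give an $L$-space \cite{osrational}, and Wu proved that such a pair cannot be purely cosmetic \cite{wu}. Ni and Wu restricted purely cosmetic pairs further \cite{niwu}, and a recent preprint announces that none exist \cite{openai}.

Less is known in the chiral case. Ichihara, Ito and Saito found obstructions from Casson-type invariants \cite{iis}. Ito treated most cables, including all iterated torus knots \cite{ito}. Varvarezos excluded pairs of opposite signs on $L$-space knots \cite{varvarezos}. Futer, Purcell and Schleimer reduced the question for any one hyperbolic knot to a finite computation \cite{fps}. To our knowledge, the case of the same sign has remained open for hyperbolic knots.

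Part of our strategy resembles Doig's work on finite surgeries \cite{doig}. She computes the correction terms of a manifold from a description as an $L$-space surgery, where the slope bounds the genus and so limits the contribution of the knot. She then shows that a second description of the manifold is incompatible with this limit. For us the second description is the other surgery. The genus bound confines a second difference of the correction terms to a short interval, while the homeomorphism forces its support to be invariant under multiplication by $q/q'$ modulo $p$. Comparisons of this kind, phrased in terms of torsion, also appear in the study of lens space surgeries \cite{kadokami,rasmussen}.

\paragraph{Outline.} Throughout, $g$ is the genus of $K$, $\Delta$ is its symmetrized Alexander polynomial, $\mu$ is its meridian, and $c$ is the core of the surgery solid torus, oriented so that $\mu=qc$ in homology. Primes refer to a second surgery $p/q'$.

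Section~\ref{secl} collects facts about $L$-space surgeries and bounds the slopes from below. In Section~\ref{secd} we compare correction terms:

\begin{thm}\label{thmd}
Suppose that $g\geq3$, $p>0$, $0<q<q'$, and $h\colon S^3_{p/q}(K)\to S^3_{p/q'}(K)$ is a homeomorphism. Put $r=2g+1$. Then
\[\Delta(t)=t^{-g}\,\frac{t^r+1}{t+1},\qquad q'=q+1,\qquad p=r(2q+1),\qquad r\mid 2q+1.\]
Moreover, $h^{-1}(c')$ is homologous to $\pm2\mu$, and $h(c)$ is homologous to $\pm2\mu'$.
\end{thm}

Thus $K$ has the Alexander polynomial of $T_{2,r}$, which does not yet identify it. In Section~\ref{secpi} we construct an obstruction for hyperbolic knots. Recall that the \emph{defect} of a real function $\varphi$ on a group is $\sup|\varphi(\alpha\beta)-\varphi(\alpha)-\varphi(\beta)|$, and that $\varphi$ is \emph{homogeneous} if $\varphi(\alpha^m)=m\varphi(\alpha)$ for all $m\in\Zed$.

\begin{thm}\label{thmq}
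Let $K$ be a hyperbolic knot with a positive $L$-space surgery. There is an integer $e$ with $0<|e|\leq 4g-2$ and the following property. Given $p/q>0$, put $P=|p-eq|$. For each integer $a$ with $0<a<P/2$, the group $\pi_1(S^3_{p/q}(K))$ carries a homogeneous function $\varphi$ of defect at most $2$ such that:
\begin{enumerate}
\item $|\varphi(c)|=\dfrac{a|e|}{pP}$;
\item if $\gamma$ is homologous to $v\mu$ and is not conjugate to a power of $c$, then $\varphi(\gamma)\in\pm\dfrac{av}{p}+\dfrac12\Zed$.
\end{enumerate}
\end{thm}

Section~\ref{secproof} proves Theorems~\ref{main} and~\ref{lspace}, and Section~\ref{secq} lists some questions.

\section{$L$-spaces and cosmetic surgery}\label{secl}

\begin{thm}[Ozsv\'ath--Szab\'o \cite{osrational}, Wu \cite{wu}]\label{osw}
If two different positive slopes on a nontrivial knot give homeomorphic manifolds, then these manifolds are $L$-spaces, and every homeomorphism between them reverses orientation.
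\end{thm}

Let $K$ be a nontrivial knot with a positive $L$-space surgery. We use the following facts.
\begin{itemize}
\item The $L$-space slopes of $K$ are those with $p/q\geq 2g-1$ \cite{osrational}.
\item $K$ is fibered \cite{ghiggini,ni}, so $\Delta$ has degree $g$. Its open book supports the tight contact structure \cite{hedden}.
\item If $g\leq2$, then $K$ is $T_{2,3}$ or $T_{2,5}$ \cite{ghiggini,frw}.
\item If $K$ is a satellite, then the companion is an $L$-space knot and the pattern is a braid \cite{hrw,bm}. In particular, the winding number is at least $2$.
\end{itemize}

A cosmetic pair satisfies a slightly stronger genus bound, and we will need the improvement.

\begin{prop}\label{slope}
Under the hypotheses of Theorem~\ref{thmd}, $p/q'>2g+2$.
\end{prop}

\begin{proof}
The manifold $S^3_{p/q}(K)$ bounds a simply connected positive definite $4$-manifold, obtained from the continued fraction expansion of $p/q$. By Theorem~\ref{osw}, $S^3_{p/q'}(K)$ bounds the same manifold with reversed orientation.

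Put $m=\lceil p/q'\rceil$. There is a negative definite $2$-handle cobordism from $S^3_{p/q'}(K)$ to $S^3_m(K)$ \cite{owensstrle}. So the $L$-space $S^3_m(K)$ bounds a negative definite $4$-manifold with trivial first homology. In this situation Greene proved that $2g\leq m-\sqrt m$ \cite[Theorem~1.1]{greene}. Since $g\geq3$, we get $m\geq9$, and hence $m\geq 2g+3$.
\end{proof}

\section{The correction terms of $S^3_{p/q}(K)$}\label{secd}

\begin{proof}[Proof of Theorem~\ref{thmd}]
Put $n=2g-1$ and $\rho=p/q'$. Then $n\geq5$ is odd, and Proposition~\ref{slope} says
\begin{equation}\label{eqslope}
\rho>n+3.
\end{equation}

\paragraph{1.} We first turn $h$ into a symmetry of a polynomial. Identify the first homology groups using $h$. The class $c'$ is a generator, so $c'=u\mu$ with $\gcd(u,p)=1$. Reversing $c'$ and $\mu'$ if necessary, assume $0<u<p/2$. Then $\mu'=uq'\mu$.

Up to a common sign, $\mu$ has self-linking $q/p$ in the first manifold and $\mu'$ has self-linking $q'/p$ in the second. Since $h$ reverses orientation,
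\begin{equation}\label{eqlink}
u^2qq'\equiv-1\pmod p.
\end{equation}
In particular, $c=-u\mu'$.

The map $h$ induces an affine bijection of $Spin^c$ structures which negates the correction terms. Take a nontrivial character of the homology group, with value $z$ on $\mu$ and value $w=z^{uq'}$ on $\mu'$. Proposition~\ref{fourier} below, applied to both surgeries, gives
\[\frac{\Delta(z)}{(1-z)(1-w^{-u})}=\pm z^{s}\,\frac{\Delta(w)}{(1-w)(1-z^{u})},\]
where the sign and the integer $s$ do not depend on the character. Put
\[F(t)=\Delta(t)(1+t+\dots+t^{u-1}).\]
Clearing denominators and changing $s$, we find that $F(t^{uq'})\mp t^sF(t)$ vanishes at every $p$th root of unity other than $1$. Modulo $t^p-1$ it is therefore an integer multiple of $1+t+\dots+t^{p-1}$. Its value at $t=1$ is $0$ or $2u$, and $0<2u<p$. Hence
\begin{equation}\label{eqsym}
F(t^{uq'})\equiv t^sF(t)\pmod{t^p-1}.
\end{equation}
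By \eqref{eqlink} and the symmetry of $\Delta$, the same holds with $uq$ in place of $uq'$, for another $s$.

\paragraph{2.} Next we describe the support of $F$. Put $R=(n+u)/2$, write
\[t^{-(u-1)/2}F(t)=\sum_{x\in\Zed+R}f(x)\,t^x,\]
and let $\Omega=\{x:f(x)\neq0\}$. The function $f$ is even, and the largest element of $\Omega$ is $R$. By \eqref{eqslope} and $u\leq(p-1)/2$,
\begin{equation}\label{eqhole}
p-2R>\frac p2-\frac p{q'}+\frac72\geq\frac72,
\end{equation}
so the elements of $\Omega$ are distinct modulo $p$. The sum of $f$ over any class modulo $u$ is $\Delta(1)=1$, so $\Omega$ meets every such class. Also $f(x)=\Delta(1)=1$ on the set
\[M=\{x\in\Zed+R:\ |x|\leq (u-n)/2-1\}.\]

By \eqref{eqsym} there is an $f$-preserving permutation $x\mapsto x^\#$ of $\Omega$ with $x^\#\equiv uq'x+\beta\pmod p$, for a constant $\beta$. Multiply by $f(x)$ and sum. Since $\sum f(x)x=\sum f(x)x^\#=0$, we get $u\beta\in p\Zed$. If $u$ is odd, then $\beta$ is an integer, so $\beta\in p\Zed$. If $u$ is even, then $\beta\in\Zed+\frac12$, so $\beta$ is an odd multiple of $p/2$. The same argument applies to $uq$. We obtain two permutations of $\Omega$,
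\begin{equation}\label{eqk}
x^*=uqx-kp,\qquad x^\#=uq'x-k'p,
\end{equation}
where $k=k(x)$ and $k'=k'(x)$ lie in $\Zed+R$. They satisfy
\[|k|\leq\frac{(uq+1)R}p,\qquad |k'|\leq\frac{(uq'+1)R}p.\]

Modulo $u$, the numbers $uqx$ and $uq'x$ do not depend on $x$, and $p$ is invertible. Since $\Omega$ meets every class, \emph{each of $k$ and $k'$ takes every value in $\Zed+R$ modulo $u$.} In particular, some $|k|$ is at least $(u-1)/2$, and so
\begin{equation}\label{eqone}
(u-1)p\leq(u+1)(n+u)\qquad\text{if }q=1.
\end{equation}

Define a third permutation $x\mapsto x'$ of $\Omega$ by $(y^\#)'=y^*$. By \eqref{eqk},
\begin{equation}\label{eqj}
qx-q'x'=jp,\qquad\text{where } j=k(y)q'-k'(y)q\ \text{ for }x=y^\#.
\end{equation}
If $u$ is even and $q+q'$ is odd, then every $j$ lies in $\Zed+\frac12$. We call this the \emph{half-integral case}. Otherwise every $j$ is an integer, and we are in the \emph{integral case}.

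\paragraph{3.} In the integral case, we claim that $u\geq n+4$.

Let $x_0$ be the least positive element of $\Omega$. Its $j$ is nonzero, since otherwise $0<x_0'<x_0$. Therefore
\[p\leq qx_0+q'R<q'x_0+q'R.\]
This gives $\rho<2R=n+u$, so $u\geq4$.

Let $k_0\in\{\frac12,1\}$ be the least positive element of $\Zed+R$, and choose $x\in\Omega$ with $k'\equiv k_0\pmod u$. If $k'=k_0$, then \eqref{eqk} gives $0<uq'x\leq p+R$, while $q'x\geq q'x_0>p-q'R$. If $k'\neq k_0$, then $|k'|\geq u-1$. In both cases,
\[(u-1)p\leq(uq'+1)R.\]
Using \eqref{eqslope} and $q'\geq2$, we get $4(u-1)(n+3)<(2u+1)(n+u)$. This rearranges to
\[n(2u-5)<(u-3)(2u-5)-3,\]
which proves the claim.

\paragraph{4.} In the half-integral case, we claim that $4\leq u\leq n+3$ is impossible. Suppose that $u$ lies in this range. Then $R\leq n+\frac32<\rho$.

If $q'=2$, then $q=1$ and $p\geq2n+7$, so \eqref{eqone} gives $u^2-(n+6)u+3n+7\geq0$. But this convex function equals $-n-1$ at $u=4$ and $-2$ at $u=n+3$. So $q'\geq3$.

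Put $\epsilon=1/q'$, so that $\rho\geq n+3+\epsilon$. The strictly concave function
\[(2u-3)(n+3+\epsilon)-(u+\epsilon)(n+u)\]
of $u$ equals $(n-1)(1-\epsilon)>0$ at $u=4$ and vanishes at $u=n+3$. It follows that
\[\frac{(uq'+1)R}p\leq u-\frac32,\]
with equality only if $u=n+3$ and $p=uq'+1$. In that event \eqref{eqlink} gives $uq\equiv1$, so $p$ divides $q+q'$, which is too small. Thus $|k'|<u-\frac32$ on $\Omega$. Since $k'$ takes every value modulo $u$, there are $x_1,x_3\in\Omega$ with
\[k'(x_1)=\tfrac12,\qquad k'(x_3)=\tfrac32.\]

Let $j_1$ and $j_3$ be the values of $j$ at $x_1^\#$ and $x_3^\#$. By \eqref{eqj}, $3j_1-j_3=(3k(x_1)-k(x_3))q'$ is an integer multiple of $q'\geq3$. So $j_1$ and $j_3$ are not both $\pm\frac12$, and therefore $(q+q')R\geq 3p/2$. This gives $(2-\epsilon)R\geq3\rho/2$, and hence
\[u=2R-n>2R-\rho\geq\frac{1+\epsilon}{2-\epsilon}\,\rho.\]
By \eqref{eqk}, each of $x=x_1,x_3$ satisfies
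\[0<x<\frac{(k'+\epsilon)\rho}{u}<\frac{(k'+\epsilon)(2-\epsilon)}{1+\epsilon}.\]
For $k'=\frac12$ the last expression is less than $\frac32$. For $k'=\frac32$ it is less than $3$, and it equals $\frac{55}{24}$ when $q'=3$. So $x_1=\frac12$ and $x_3\in\{\frac32,\frac52\}$, with $x_3=\frac32$ if $q'=3$.

Now apply \eqref{eqj} to $x=x_1$ and $x=x_3$ themselves. For both, $|jp|\leq q'(x+R)\leq q'(n+4)<3p/2$, so
\[qx_1-q'x_1'=\pm p/2,\qquad qx_3-q'x_3'=\pm p/2.\]
A common factor of $q$ and $q'$ would divide $p$, so $\gcd(q,q')=1$. Adding or subtracting the two equations shows that $q'$ divides $x_3+x_1$ or $x_3-x_1$. This forces $q'=3$ and $x_3=\frac52$, a contradiction.

\paragraph{5.} In either case, we claim that $u\geq n+4$ is impossible. Suppose it holds. Then $M\subset\Omega$ consists of $L=u-n-1\geq3$ consecutive points, and $2R=2n+1+L$.

Write $q/q'=b/b'$ in lowest terms. Since $\gcd(q,q')$ is prime to $p$, equation \eqref{eqj} gives, for $x,y\in\Omega$,
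\begin{equation}\label{eqred}
b(2x)\equiv b'(2x'),\qquad b(x-y)\equiv b'(x'-y')\pmod p.
\end{equation}
If $u$ is odd, we also have $bx\equiv b'x'\pmod p$.

\emph{Suppose $b'=2$.} If $u$ is odd, take $x=1\in M$. Then $2x'\equiv1$, so $|2x'|\geq p-1$. If $u$ is even, take $x'=\frac12\in M$. Then the odd integer $2x$ is congruent to $2$, so $|2x|\geq p-2$. Both conclusions contradict \eqref{eqhole}.

\emph{Suppose $(q,q')=(2,3)$.} If $u$ is odd, take $x'=1$. Then $2x\equiv3$, so $|2x|\geq p-3$. If $u$ is even, then $L\geq4$, and we take $x=\frac32$. Then $2x'\equiv2$, so $|2x'|\geq p-2$. Again both conclusions contradict \eqref{eqhole}.

\emph{Suppose $(q,q')=(1,3)$.} Then $n+u<5p/6$, so \eqref{eqone} gives $u\leq10$. Hence $n=5$ and $u\in\{9,10\}$. Now \eqref{eqone} gives $p\leq18$, contradicting \eqref{eqslope}.

\emph{Finally, suppose $q'\geq4$ and $b'\geq3$.} We first show that $2R\geq p/2$. The differences $(x+1)'-x'$, for $x,x+1\in M$, are congruent modulo $p$ and have size at most $2R$. If $2R<p/2$, they all equal one integer $\theta$. Since $q'\theta\equiv q\pmod p$ and $0<q<q'$, we have $|\theta|\geq(p-q)/q'>n+2$. Then
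\[(L-1)(n+2)<(L-1)|\theta|\leq 2R=2n+1+L,\]
which gives $L<3$, a contradiction.

Therefore
\[L\geq \frac p2-2n-1>\Big(\frac{q'}2-2\Big)n+\frac{3q'}2-1\geq q'+1.\]
So $M$ contains $b'$ consecutive points $x$ with $|x|\leq b'/2$. By \eqref{eqred}, the corresponding numbers $x'-bx/b'$ fill out a coset of $(p/b')\Zed$ in $\mathbb R/p\Zed$. One of them is within $p/(2b')$ of $p/2$. As $|x'|\leq R$ and $|bx/b'|\leq b/2$, it follows that $p-2R\leq p/b'+b$. By \eqref{eqhole},
\[p\Big(\frac12-\frac1{q'}-\frac1{b'}\Big)<b-\frac72.\]
If $b'=3$, then $q'\geq6$, so the left side is nonnegative and the right side is negative. If $b'\geq4$, then $p>8b'$, so the left side is at least $4b'-16\geq b'-4>b-\frac72$. This proves the claim.

\paragraph{6.} By steps 3--5, we are in the half-integral case and $u=2$. Then $R=r/2<\rho/2$, so every $j$ is $\pm\frac12$.

Let $x\in\Omega$ be positive. If $j=-\frac12$, then $x'>\rho/2>R$. So $j=\frac12$, and
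\[-x'=\frac{p/2-qx}{q'}>0.\]
Thus the positive part of $\Omega$ is mapped into itself by an injective strict contraction, and so it is the single point $R$. This gives $\Delta(t)(1+t)=t^{-g}(1+t^r)$ and $p=(q+q')r$.

Since $R^*=\pm R$, equation \eqref{eqk} reads $2q\mp1=2k(q+q')$ with $2k$ an integer. The only possibility is $2q+1=q+q'$. Hence $q'=q+1$ and $p=r(2q+1)$. Now \eqref{eqlink} says that $p$ divides $(2q+1)^2$, so $r$ divides $2q+1$. The homology classes of the cores were found in step 1.
\end{proof}

We use the standard labeling of $Spin^c(S^3_{p/q}(K))$ by $\Zed/p$ \cite{osrational,niwu}, in which adding $1$ corresponds to adding the dual of $c$.

\begin{prop}\label{fourier}
Let $Y=S^3_{p/q}(K)$ be an $L$-space, with $p>q>0$. If $\zeta^p=1$ and $\zeta\neq1$, then
\[\sum_{i\in\Zed/p}d(Y,i)\,\zeta^i=\frac{-2\zeta^q\,\Delta(\zeta^q)}{(1-\zeta)(1-\zeta^q)}.\]
\end{prop}

\begin{proof}
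Let $d_0(i)$ be the correction terms of $p/q$-surgery on the unknot. The recursion of \cite[Proposition~4.8]{osabsolute} gives $d_0(i+q)-d_0(i)=(2i+1-p)/p$ for $0\leq i<p$. Since $\sum_{i=0}^{p-1}i\zeta^i=p/(\zeta-1)$, we get
\[\sum_i d_0(i)\zeta^i=\frac{-2\zeta^q}{(1-\zeta)(1-\zeta^q)}.\]

Define the torsion coefficients $t_s$ by $\Delta(z)=1+z^{-1}(1-z)^2\sum_{s\in\Zed}t_{|s|}z^s$. They vanish for $s\geq g$. For $0\leq i<p$, the surgery formula \cite{osrational,niwu} says
\[d(Y,i)=d_0(i)-2\max\big(t_{\lfloor i/q\rfloor},\,t_{\lceil(p-i)/q\rceil}\big).\]
Because $p\geq(2g-1)q$, at most one of the two terms in the maximum is nonzero. So the knot contributes
\[-2\,\frac{1-\zeta^q}{1-\zeta}\sum_{s\in\Zed}t_{|s|}\zeta^{qs}=\frac{-2\zeta^q\,(\Delta(\zeta^q)-1)}{(1-\zeta)(1-\zeta^q)}.\]
Adding the two expressions proves the formula.
\end{proof}

\section{The fundamental group of $S^3_{p/q}(K)$}\label{secpi}

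The construction below is modeled on the recalibration of cyclic orders at singular leaves by Boyer, Gordon and Hu \cite{bgh}. We work directly with a cocycle.

\begin{proof}[Proof of Theorem~\ref{thmq}]
Write $Y=S^3_{p/q}(K)$ and $G=\pi_1(Y)$.

\paragraph{1.} We recall the flow on $Y$. The monodromy of $K$ is pseudo-Anosov. The stable leaves of its suspension flow meet the boundary torus in the \emph{degeneracy locus}. By \cite[Theorem~8.8]{gabai}, this is either a union of meridians or a single curve $\delta$ of integer slope $e$ with $|e|\leq4g-2$. Since the open book is tight, its fractional Dehn twist coefficient is positive \cite{hkm}, which excludes the first possibility. Also $e\neq0$, because $\delta$ is transverse to the fibers.

The filling slope meets $\delta$ in $P\geq3$ points. So the flow extends to a pseudo-Anosov flow on $Y$ in which $c$ is a singular orbit with $P$ prongs \cite{fried}. We use the following standard facts \cite{fm,fenley}.
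\begin{itemize}
\item The lifted flow has $\widetilde Y\cong\Orb\times\mathbb R$, where the orbit space $\Orb$ is a plane. The group $G$ acts on $\Orb$, preserving orientation and the stable and unstable singular foliations.
\item Prongs are properly embedded rays, and a leaf contains at most one singular point. An unstable leaf meets a stable leaf at most once.
\item An element of $G$ which preserves a stable leaf fixes a point of $\Orb$.
\item If $\gamma\in G$ preserves no stable leaf, then there is a stable leaf $A$ such that $\gamma A$ separates $A$ from $\gamma^2A$. This is the existence of an axis \cite[Theorem~A]{fenley}.
\end{itemize}

Let $C\subset\Orb$ be the discrete set of lifts of $c$. The stable prongs at $x\in C$ divide $\Orb\setminus\{x\}$ into $P$ \emph{sectors}. We include in each sector the prong along its clockwise edge. For a path $\sigma$ in $\Orb\setminus C$, let $\nu_x(\sigma)\in\Zed$ be the net number of sectors through which it advances counterclockwise about $x$. If $\sigma$ is a loop, this is $P$ times its winding number about $x$.

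Call $x\in C$ a \emph{center} of three points of $\Orb\setminus C$ if they lie in three different sectors at $x$. By Proposition~\ref{center} below, a triple has at most one center, and $|\nu_x(\sigma)|\leq1$ for all but finitely many $x$.

\paragraph{2.} We define $\varphi$. Let $\eta$ be a closed $1$-form on $Y\setminus c$ with period $\pm1/p$ on $\mu$. It has period $\pm1$ on the meridian of $c$. Choose the sign so that the integral of $\eta$ over a loop in the preimage of $Y\setminus c$ in $\widetilde Y$ is the sum of the winding numbers of its projection about the points of $C$.

Let $[t]$ be the integer nearest to $t$, with the convention that $[t]=t$ for $t\in\Zed+\frac12$. For a path $\sigma$ from $y$ to $z$ in the preimage of $Y\setminus c$, set
\[\psi(y,z)=a\int_\sigma\eta-\sum_{x\in C}\Big[\frac{a\,\nu_x(\sigma)}P\Big].\]
Here and below we suppress the projection to $\Orb$. The sum is finite because $a<P/2$. Adding a loop to $\sigma$ changes both terms by $a$ times the sum of its winding numbers, so $\psi$ does not depend on $\sigma$. It is antisymmetric and $G$-invariant.

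For a triangle with sides $\sigma_1,\sigma_2,\sigma_3$ and vertices $y_0,y_1,y_2$, we have
\[\psi(y_0,y_1)+\psi(y_1,y_2)+\psi(y_2,y_0)=\sum_{x\in C}\ \sum_{i=1}^3\left(\frac{a\nu_x(\sigma_i)}P-\Big[\frac{a\nu_x(\sigma_i)}P\Big]\right).\]
The function $t-[t]$ is odd and has period $1$. If two vertices lie in the same sector at $x$, then the $\nu_x(\sigma_i)$ are congruent modulo $P$ to $0,\nu,-\nu$ in some order, and the inner sum vanishes. At a center, the inner sum lies in $\frac12\Zed$ and has size less than $\frac32$. So the left side has size at most $1$, and it vanishes if the triple has no center.

Thus $\gamma\mapsto\psi(y,\gamma y)$ has defect at most $1$. Its homogenization
\[\varphi(\gamma)=\lim_{m\to\infty}\frac{\psi(y,\gamma^my)}m\]
has defect at most $2$ \cite[Lemma~2.58]{calegari}. It does not depend on $y$, since changing $y$ changes $\psi(y,\gamma^m y)$ by at most $2$.

\paragraph{3.} The curve $\delta$ is homotopic to $c^{\pm P}$, and $\int_\delta\eta=\pm e/p$. A lift of any iterate of $\delta$ projects into a single stable prong, so all of its $\nu_x$ vanish. Hence $P|\varphi(c)|=a|e|/p$, which is the first assertion.

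\paragraph{4.} Let $\gamma$ be as in the second assertion. It fixes no point of $C$. For every $y$,
\[\psi(y,\gamma y)\in\pm\frac{av}p+\frac12\Zed.\]
It suffices to find $y$ such that no triple $(y,\gamma^my,\gamma^{m+1}y)$ with $m\geq1$ has a center, for then $\psi(y,\gamma^my)=m\psi(y,\gamma y)$.

If $\gamma$ fixes a point of $\Orb$, take $y$ to be that point. Otherwise, take a stable leaf $A$ such that $\gamma A$ separates $A$ from $\gamma^2A$. By induction, $B=\gamma^mA$ separates $A$ from $D=\gamma^{m+1}A$ for each $m\geq1$. Choose $y\in A\setminus C$. If $A$ contains a point $x_0\in C$, choose $y$ on the prong belonging to the sector at $x_0$ that contains $\gamma A$.

Suppose that $x$ is a center of the triple. If $x\in A$, then $B$ and $D$ lie in one sector at $x$. If $x\in D$, then $A$ and $B$ do. If $x\in B$, then $\gamma^my$ and $D$ lie in one sector, by the choice of $y$. So $x$ is on none of the three leaves, and they lie in three different open sectors. But then the closed sectors containing $A$ and $D$ form a connected set disjoint from $B$, a contradiction.
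\end{proof}

\begin{prop}\label{center}
Three points of $\Orb\setminus C$ have at most one center. For each path $\sigma$ in $\Orb\setminus C$, we have $|\nu_x(\sigma)|\leq1$ for all but finitely many $x\in C$.
\end{prop}

\begin{proof}
Let $x$ be a center, and let $x'$ be another point of $C$. The stable leaf of $x'$ lies in one open sector at $x$. The complement of that open sector is connected and contains at least two of the three points. These two lie in one sector at $x'$, so $x'$ is not a center.

For the second statement, homotope $\sigma$ in $\Orb\setminus C$ to a finite concatenation of arcs in stable and unstable leaves. Each arc has $|\nu_x|\leq1$ for every $x$. Since $P\geq3$, its $\nu_x$ is determined by the sectors containing its endpoints. All but finitely many $x$ are not the center of any three of these endpoints. For such an $x$, the endpoints occupy at most two sectors, so the contributions of the arcs telescope to $0$ or $\pm1$.
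\end{proof}

\section{Proof}\label{secproof}

\begin{proof}[Proof of Theorem~\ref{main}]
After mirroring, both slopes are positive. They have the same numerator, since it is the order of the first homology. So we have an orientation-reversing homeomorphism
\[h\colon Y=S^3_{p/q}(K)\longrightarrow Y'=S^3_{p/q'}(K),\qquad 0<q<q',\]
between $L$-spaces, by Theorem~\ref{osw}. For torus knots the theorem is known \cite{rong,iis}, so assume that $K$ is not a torus knot. Then $g\geq3$, and Theorem~\ref{thmd} applies. In particular, $r\geq7$, $q\geq(r-1)/2\geq3$, and $p\geq r^2$.

\paragraph{1.} Suppose that $K$ is a satellite. Each JSJ torus of its exterior bounds a solid torus $V\supset K$ on one side and the exterior $E(J)$ of a companion $J$ on the other. The winding number $w$ of $K$ in $V$ is at least $2$, and the nonconstant polynomial $\Delta_J(t^w)$ divides $\Delta(t)$. The roots of $\Delta_J(t^w)$ are permuted by multiplication by $w$th roots of unity, and all satisfy $t^r=-1$. So $w$ divides $r$, and hence $p$.

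Let $V_{p/q}$ be the result of the surgery inside $V$. By \cite[Lemma~3.3]{gordon}, its first homology is $\Zed\oplus\Zed/\gcd(p,w)=\Zed\oplus\Zed/w$, and the rationally null-homologous slope on its boundary is $p/(qw^2)$ in the coordinates of $J$. The same holds for $q'$.

For denominators at least $3$, the JSJ tori of a surgery are those of the knot exterior, unless $K$ is a cable and the outermost piece fills to a solid torus \cite{lackenby,sorya}. The torsion just computed excludes this exception. So we may assume that $h$ takes $\partial E(J)$ to $\partial E(J')$ for a companion $J'$, of winding number $w'$ say. On each of these tori, the knot exterior is the only side with torsion-free first homology. Hence $h(E(J))=E(J')$.

This homeomorphism preserves the longitude and, by \cite{gl}, the meridian. It reverses orientation, so it negates slopes. But it must take $p/(qw^2)$ to $p/(q'w'^2)$, and both are positive. This is a contradiction.

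\paragraph{2.} Suppose that $K$ is hyperbolic. Take $e$ from Theorem~\ref{thmq}, so that $|e|\leq2r-4$. Then
\[P=|p-eq|\geq4q+r\geq3r-2,\qquad P'=|p-eq'|\geq4q+4-r\geq r+2.\]
Identify the fundamental groups using $h$. A fiber of $K$ in $Y'$ has genus $g$, and its boundary wraps $p$ times around $c'$. So $(c')^p$ is a product of $g$ commutators. On such a product, a homogeneous function of defect at most $2$ has size at most $2(2g-1)=2r-4$ \cite{calegari}.

Let $\varphi$ be given by Theorem~\ref{thmq} for $Y$, with $a=r-1$. Then
\[|\varphi(c')|\leq\frac{2r-4}p.\]
If $c'$ is not conjugate to a power of $c$, then $\varphi(c')\in\pm(2r-2)/p+\frac12\Zed$, because $c'$ is homologous to $\pm2\mu$. These two statements force $p\leq8r-12$, which is false since $p\geq r^2$ and $r\geq7$. So $c'$ is conjugate to $c^m$ for some $m\neq0$.

Now let $\varphi'$ be given by Theorem~\ref{thmq} for $Y'$, with $a=1$. Homogeneous functions of finite defect are invariant under conjugation, so
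\[0<|m|\,|\varphi'(c)|=|\varphi'(c')|=\frac{|e|}{pP'}<\frac2p.\]
Thus $\varphi'(c)\notin\pm2/p+\frac12\Zed$. Since $c$ is homologous to $\pm2\mu'$, it must be conjugate to a power $(c')^{m'}$. Then $\varphi'(c')=mm'\varphi'(c')$, so $m=\pm1$.

In homology this says $2\mu=\pm c$, that is, $2q\equiv\pm1\pmod p$. This is impossible, since $0<2q-1<2q+1<p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lspace}]
Pairs of the same sign are covered by Theorem~\ref{main}, and the slope $0$ is distinguished by homology. A nontrivial $L$-space knot has no chirally cosmetic pair of opposite signs \cite{varvarezos}. It has no purely cosmetic pair, since that would require $\tau(K)=0$ \cite{niwu}, whereas $\tau(K)=g$.
\end{proof}

\section{Questions}\label{secq}

Can a knot have a chirally cosmetic pair $p/q$, $-p/q'$ with $q,q'>0$ and $q\neq q'$? Such a manifold is not an $L$-space, so the slope need not bound the genus, and Section~\ref{secd} does not apply.

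Which manifolds $Y$ have the property that $Y$ and $-Y$ are both positive non-integral $L$-space surgeries, on possibly different knots? Step 1 of Section~\ref{secd} then relates two polynomials rather than one.

Theorem~\ref{thmq} shows that, when $P$ is large, a knot in $S^3_{p/q}(K)$ with small rational genus has a very restricted homology class. Can it be used to sharpen the results of Calegari and Gordon \cite{cg} for these manifolds?

\section{Acknowledgements}

This paper owes its use of correction terms to \cite{doig} and the idea behind Section~\ref{secpi} to \cite{bgh}. The use of quasimorphisms to bound rational genus follows \cite{calegari,cg}, and the use of JSJ tori for satellites follows \cite{ito,lackenby,sorya}.

\end{document}
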